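\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\mathbf k}
\newcommand{\g}{\mathfrak g}
\newcommand{\al}{\alpha}
\newcommand{\one}{\mathbf 1}
\newcommand{\bA}{\mathbf A}
\newcommand{\bR}{\mathbf R}
\newcommand{\K}{\mathsf K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathscr E}
\newcommand{\cU}{\mathscr U}
\newcommand{\hC}{\widehat{\mathscr C}}
\newcommand{\hA}{\widehat{\mathcal A}}
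\newcommand{\hM}{\widehat M}
\newcommand{\hN}{\widehat N}
\newcommand{\hL}{\widehat L}
\newcommand{\hQ}{\widehat Q}
\newcommand{\D}{\mathscr D}
\newcommand{\tLa}{\widetilde\Lambda}
\newcommand{\rr}{\mathbf r}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gmod}{\text{-}\mathrm{gmod}}
\newcommand{\proj}{\text{-}\mathrm{proj}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\EXT}{EXT}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\wt}{wt}

\title[Rigid categorification of quantum groups]
{Rigid monoidal categorification of quantum groups and bosonic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a quiver Hecke algebra of finite type over an arbitrary field.
By adjoining duals to the category $R\gmod$, we construct two rigid abelian
monoidal categories and classify their simple objects. The Grothendieck ring
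of the first is an integral form of the whole quantum group $U_q(\g)$, and
that of the second is an integral form of the bosonic extension $\hA$.
The braid symmetries of $\hA$ lift to monoidal autoequivalences.
In simply-laced type the second category is a graded lift of the
Hernandez--Leclerc category, and this gives the braid autoequivalences of the
latter conjectured by Kashiwara--Kim--Oh--Park.
In arbitrary symmetrizable type we obtain rigid triangulated categories.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The finite-dimensional graded modules over the quiver Hecke algebras of
Khovanov--Lauda and Rouquier form an abelian monoidal category $R\gmod$,
whose Grothendieck ring is a half of the quantum group $U_q(\g)$
(\cite{KL,R}). This category is not rigid. Kashiwara--Kim--Oh--Park showed
that duals appear once certain determinantial modules are inverted
(\cite{Loc1}), and that the resulting categories are rigid (\cite{Loc2}).
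These duals are fractions of the original modules, so the Grothendieck ring is
only localized. Two larger algebras suggest that there should be
categories in which the duals are independent of the original modules.

The first is the \emph{bosonic extension} $\hA$. It is generated by copies of
the half of $U_q(\g)$ indexed by $\Z$, each of which should be dual to the
preceding one. In simply-laced finite type, $\hA$ is the quantum Grothendieck
ring of the Hernandez--Leclerc category $\mathscr C^0$ of modules over a
quantum affine algebra (\cite{HL}). Since $\mathscr C^0$ has no grading, it
categorifies $\hA$ only at $q=1$. In type $A$, a graded categorification is
given by the category $\mathcal T_N$ of Kang--Kashiwara--Kim (\cite{KKK}),
which was the model for \cite{Loc1}. In the non-simply-laced finite types,
$\hA$ is called the quantum \emph{virtual} Grothendieck ring
(\cite{KO,JLO}). The braid group acts on $\hA$ (\cite{Braid,JLO,Sym}), and it
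was conjectured in \cite{Braid} that this action comes from monoidal
autofunctors of $\mathscr C^0$. More recently, Qunell gave an additive
categorification of the subalgebra generated by two adjacent copies
(\cite{Qu}), and Bi categorified the subalgebras attached to positive
braids in symmetric type (\cite{Bi}).

The second algebra is $U_q(\g)$ itself, where the copies are indexed by
$\Z/2\Z$. The $2$-category of Khovanov--Lauda and Rouquier categorifies its
idempotented form. In simply-laced type, $U_q(\g)$ was realized by Hall
algebras of $2$-periodic complexes (\cite{Br}) and by sheaves on cyclic quiver
varieties, which provide a positive basis (\cite{Qin,LW}; see also \cite{BG}).
For the related algebras of Coulomb branches, rigid categories were
constructed in \cite{CW}. We know of no earlier rigid abelian
categorification of $U_q(\g)$ or of $\hA$ for a general simple Lie algebra.

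\medskip
Our main result is that both categorifications exist, in every finite type and
over every field (Theorem~\ref{thm:main}). We construct rigid abelian graded
monoidal categories $\cU$ and $\hC$, with objects of finite length, which
contain $R\gmod$ as a monoidal Serre subcategory and satisfy
\[
\Q(q)\otimes_{\Z[q^{\pm1}]}K(\cU)\simeq U_q(\g),\qquad
\Q(q)\otimes_{\Z[q^{\pm1}]}K(\hC)\simeq\hA.
\]
In $\cU$ the generators $t_i$ become invertible objects, and $e_i$ and $f_i$
become dual to each other up to these. The simple objects of $\cU$ are indexed
by two simple $R$-modules and an element of the root lattice. Those of $\hC$
are indexed by finitely supported sequences of simple $R$-modules. In
particular, $U_q(\g)$ and $\hA$ have bases with positive structure constants
in all finite types.

As in \cite{KKK,Loc1}, duals are produced by inverting a simple quotient of a
convolution product. Here the localization is carried out in a homotopy
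category. We first define an additive monoidal category $\cP$ in which letters
of adjacent copies can be contracted, and find a basis for its morphisms to
the unit (Theorem~\ref{thm:hom}). The localization does not change these
morphisms, and by rigidity they determine all the others. This gives a
filtration whose layers are described by tensor products of quiver Hecke
algebras (Theorem~\ref{thm:strata}). Up to this point $\g$ may be any
symmetrizable Kac--Moody algebra. In finite type, the standard $t$-structures
of the layers glue to one for which duality and tensor product are exact.

Our second result describes the exact monoidal functors defined on $\hC$
(Theorem~\ref{thm:univ}). It extends the generalized Schur--Weyl duality of
\cite{KKK,KP,Aff}. Applying it to the reflected duality data considered in
\cite{PBW,Aff}, we lift the braid symmetries of $\hA$ to monoidal
autoequivalences (Theorem~\ref{thm:braid}). Finally, in simply-laced type the
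ungraded form of $\hC$ is equivalent to $\mathscr C^0$ (Theorem~\ref{thm:HL}).
This extends Fujita's equivalence for the subcategory attached to a Dynkin
quiver (\cite{Fu}), and it gives the autoequivalences conjectured in
\cite{Braid} for the generators of the braid group. The braid relations hold
as isomorphisms of functors; we prove that these isomorphisms are monoidal
only up to a bicharacter of the root lattice. We do not compare the simple
objects of $\cU$ with the bases of \cite{Qin,LW,BG}.

\medskip
Section~1 fixes the notation. Section~2 constructs $\cP$ and proves the basis
theorem. Section~3 treats the localization and proves the main theorem.
Section~4 studies functors defined on $\hC$, and Section~5 applies them to
braid symmetries and quantum affine algebras.

\section{Preliminaries}

\subsection{Quantum groups and bosonic extensions}

We fix a symmetrizable Cartan datum as in \cite[\S1.1]{Loc1}, with simple
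roots $\al_i$ ($i\in I$) and root lattice $\mathsf Q$, and put
$q_i=q^{(\al_i,\al_i)/2}$. We treat two cases at the same time:
\[
\text{(B)}\quad \mathsf N=\Z,\ \ \mathsf G=0;\qquad\qquad
\text{(U)}\quad \mathsf N=\Z/2\Z,\ \ \mathsf G=\mathsf Q.
\]
An element $a=(i,n)\in I\times\mathsf N$ is a \emph{letter}, of \emph{colour}
$i$ and \emph{level} $n$. Put $a^+=(i,n+1)$. Define $\kappa_a\in\mathsf G$ to
be $0$ in case (B) and $(-1)^n\al_i$ in case (U).

Let $\bA$ be the $\Q(q)$-algebra generated by elements $y_a$ and by the group
algebra of $\mathsf G$, with basis $t_\kappa$, subject to the following
relations. The $y_a$ of each level satisfy the quantum Serre relations. In
case (B), for $m<n$,
\[
y_{i,m}y_{j,n}=q^{(-1)^{n-m+1}(\al_i,\al_j)}y_{j,n}y_{i,m}
+\delta_{i,j}\delta_{n,m+1}(1-q_i^2).
\]
In case (U),
\[
t_\kappa y_{j,n}=q^{(-1)^n(\kappa,\al_j)}y_{j,n}t_\kappa,\qquad
[y_{i,0},y_{j,1}]=\delta_{i,j}(1-q_i^2)(t_{\al_i}-t_{-\al_i}).
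\]
In case (B), $\bA$ is the bosonic extension $\hA$. In case (U), it is
$U_q(\g)$, with $e_i=y_{i,0}/(1-q_i^2)$ and $f_i=y_{i,1}/(q_i-q_i^{-1})$.

\subsection{Quiver Hecke algebras}

Let $R$ be the quiver Hecke algebra over a field $\kk$ attached to polynomials
$Q_{i,j}(u,v)$, with the conventions of \cite[\S1.2]{Loc1}. We write $q$ for
the grading shift, $\HOM$ for the graded space of morphisms, $\circ$ for the
convolution product, $M\nabla N$ for the head of $M\circ N$, and $L(i)$ for the
simple $R(\al_i)$-module. The Grothendieck group tensored with $\Q(q)$ is
denoted by $K_q$. By \cite{KL,R}, $K_q(R\proj)$ is the algebra generated by
the classes $[R(\al_i)]$ subject to the quantum Serre relations. Functors are
$\kk$-linear, subcategories are stable under $q^{\pm1}$, and grading shifts
are often omitted.

A \emph{multiword} $\nu=(\nu^n)_{n\in\mathsf N}$ is a family of finite
sequences in $I$, almost all empty. Its weight is the family
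$\beta=(\beta_n)$ of the weights of the $\nu^n$. Each of its $|\nu|$ positions
$p$ has a level and a colour $i$, and carries a variable $x_p$ of degree
$(\al_i,\al_i)$. \emph{The notation $p<p'$ always implies that $p$ and $p'$
have the same level.} Put
\[
\bR(\beta)=\bigotimes_{n}R(\beta_n),\qquad P_\nu=\bR(\beta)e(\nu),\qquad
L_\nu=P_\nu\big/\textstyle\sum_pP_\nu x_p.
\]
The Koszul complex of the $x_p$ is a projective resolution of $L_\nu$. Let
$\cS(\beta)$ be the thick subcategory of the homotopy category
$\mathrm K^b(\bR(\beta)\proj)$ generated by the $L_\nu$. For a class
$\mathcal X$ of objects of a triangulated category, $\langle\mathcal X\rangle$
is its closure under extensions and direct summands.

\begin{lem}\label{lem:gen}
In finite type, $\cS(\beta)$ consists of all complexes with finite-dimensional
cohomology. Its standard $t$-structure has heart $\bR(\beta)\gmod$, and
\[
\cS(\beta)^{\le0}=\langle L_\nu[k]\mid k\ge0\rangle,\qquad
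\cS(\beta)^{\ge0}=\langle L_\nu[k]\mid k\le0\rangle.
\]
\end{lem}

\begin{proof}
The algebras $R(\beta_n)$ have finite global dimension (\cite{Mc}; see also
\cite{Kato}), and their simple modules are absolutely simple. Hence
$\bR(\beta)$ has finite global dimension $d$. A finite-dimensional module $M$
is a quotient of a sum of modules $P_\nu/\sum_pP_\nu x_p^\ell$, which are
filtered by copies of $L_\nu$. So there is an exact sequence
$0\to M'\to N_d\to\dots\to N_0\to M\to0$ with every $N_k$ filtered by modules
$L_\nu$. Since $\Ext^{d+1}(M,M')=0$, the module $M$ is a summand of the complex
$N_\bullet$. The contragredient duality permutes the $L_\nu$, so the same
argument applies to right resolutions.
\end{proof}

\subsection{Monoidal categories}\label{sec:mon}

The right dual of $X$ is denoted by $\D X$. It comes with a morphism
$X\circ\D X\to\one$ that induces $\Hom(Z,X)\simeq\Hom(Z\circ\D X,\one)$.
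Morphisms $X\circ Y\to\one$ and $\one\to Y\circ X$ form a
\emph{quasi-adjunction} if the two composites $X\to X\circ Y\circ X\to X$ and
$Y\to Y\circ X\circ Y\to Y$ are isomorphisms. In that case the first morphism
identifies $Y$ with $\D X$ (\cite[Lemma A.2]{KKK}).

Our triangulated monoidal categories are obtained from the homotopy category
of an additive monoidal category by dividing by a thick ideal and splitting
idempotents. They are thus homotopy categories of stable $\infty$-categories
with a biexact product. In such a category the objects having a right (or
left) dual form a thick subcategory, on which the dual is an exact functor.

\section{Contractions}

In this section $R$ is of arbitrary symmetrizable type.

\subsection{Boards}

An \emph{edge} of a multiword is an ordered pair of positions $(p,r)$ of
levels $n$ and $n+1$. It is a \emph{chord of type $(i,n)$} if both positions
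have colour $i$. We call $p$ its \emph{initial} end and $r$ its \emph{final}
end. In case (U), $(p,r)$ and $(r,p)$ are two different edges.

\begin{df}
A \emph{board} is a triple $X=(\nu,\Gamma,\kappa)$, where $\nu$ is a
multiword, $\kappa\in\mathsf G$, and $\Gamma$ is a set of edges such that
\[
(p,r)\in\Gamma,\quad p'\le p,\quad r'\ge r\quad\Longrightarrow\quad
(p',r')\in\Gamma.
\]
An edge $e\in\Gamma$ is a \emph{corner} if
$X-e:=(\nu,\Gamma\setminus\{e\},\kappa)$ is a board.
\end{df}

The set $\Gamma$ records which pairs may be contracted. Put $|X|=|\nu|$. If a
corner $e$ is a chord of type $a$, let $X/e$ be the board obtained by deleting
the two ends of $e$ and adding $\kappa_a$ to $\kappa$.

The product $XX'$ is formed by concatenating the words in each level, adding
the elements of $\mathsf G$, and taking $\Gamma\sqcup\Gamma'$ together with
all edges from a position of $X$ to a position of $X'$. This product is
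associative, and a corner of $X$ remains a corner of $AXB$. A letter is a
board with one position. The board with no position and third entry $\kappa$
is denoted by $\K_\kappa$, and $\K_a=\K_{\kappa_a}$. A \emph{monomial} is a
product of letters and of boards $\K_\kappa$.

\subsection{Operators}

Choose a total order on $I$, and let $\zeta_{i,j}(u,v)$ be $Q_{i,j}(u,v)$, $1$
or $(v-u)^{-1}$ according as $i<j$, $i>j$ or $i=j$. We drop the indices when
they are the colours of the variables.

A \emph{matching} $\pi$ of $\nu$ is a set of disjoint chords. Let $\kk[\pi]$ be
the quotient of $\kk[x]$ by the relations $x_p=x_r$ for $(p,r)\in\pi$, and
$\kk(\pi)$ its field of fractions. Put
\[
W(\nu)=\bigoplus_\pi\kk(\pi)\ \supset\ W(X)=\bigoplus_{\pi\subset\Gamma}\kk(\pi).
\]
For consecutive positions $p<p'$, their transposition $s$ gives a map
$W(\nu)\to W(s\nu)$ by transport of structure. Define
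\[
\tau h=s\bigl(\zeta(x_p,x_{p'})h\bigr)\qquad\text{or}\qquad
\tau h=\frac{sh-h}{x_p-x_{p'}}
\]
according as the colours of $p,p'$ are different or equal. In both cases the
term containing $s$ is $s(\zeta(x_p,x_{p'})h)$. These are the formulas of the
polynomial representation (\cite{KL,R}), so they make
$\bigoplus_\nu W(\nu)$ a module over $\bR=\bigoplus_\beta\bR(\beta)$.

The \emph{elementary operators} between the spaces $W(X)$ are the following.
\begin{enumerate}[(a)]
\item The multiplications by the $x_p$, called \emph{dots}.
\item The operators $\tau$, when $s\Gamma=\Gamma$.
\item For a corner $e=(p,r)$, the inclusion $\iota\colon W(X-e)\to W(X)$ and
the map $\iota'\colon W(X)\to W(X-e)$. The latter is multiplication by
$x_p-x_r$ if $e$ is a chord, and the identity otherwise.
\item For a corner $e=(p,r)$ which is a chord, the \emph{contraction}
\[
(\epsilon_eh)_\pi=\zeta_e\,h_{\pi\cup\{e\}},\qquad
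\zeta_e=\prod_{p'>p}\zeta(x_p,x_{p'})\prod_{r'<r}\zeta(x_{r'},x_r).
\]
Here $x_p=x_r$ is renamed $z$, and $\epsilon_e$ takes values in the space
$W(X/e)$ formed over the field $\kk(z)$.
\end{enumerate}

The contraction can also be described as follows. Let $g\in\bR$ be the
product of the $\tau$'s which moves $p$ to the end of its level and $r$ to the
beginning of its level, and let $e_0$ be the resulting chord. Then
$\zeta_{e_0}=1$, and
\begin{equation}\label{eq:cap}
\epsilon_e=\epsilon_{e_0}\,g\qquad\text{on }W(X).
\end{equation}
Indeed, each term of $g$ other than the leading one contributes a component of
$h$ containing a chord $(p',r')\ne e$ with $p'\ge p$ and $r'\le r$. Such a
chord is not in $\Gamma$, because $e$ is a corner.

\subsection{A basis theorem}

Let $\mu$ be a perfect matching of $\nu$. An \emph{inversion} of $\mu$ is a
pair $p<p'$ such that either $p$ is initial and $p'$ is final, or both are
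initial and their partners satisfy $r<r'$. Let $\ell(\mu)$ be the number of
inversions, and $\zeta_\mu\in\kk(\mu)^\times$ the product of the
$\zeta(x_p,x_{p'})$ over them. We call $\mu$ \emph{standard} if $\ell(\mu)=0$.
A chord of a standard matching joins the $k$-th position from the end of a
level to the $k$-th position of the next level, for some $k$.

There is a unique level-preserving permutation $w_\mu$ which makes $\mu$
standard and keeps the final ends of each level in order. Its inversions are
those of $\mu$. Write $w_\mu=uv$, where $v$ is a shuffle moving the final ends
to the front and $u$ permutes the initial ends. Choose reduced expressions and
put
\[
d_\mu h=(\tau_u\tau_vh)_{w_\mu\mu}\ \in\ \kk(w_\mu\mu)=\kk(\mu).
\]
Expanding the $\tau$'s gives
\begin{equation}\label{eq:tri}
d_\mu h=\zeta_\mu h_\mu+\bigl(\text{terms in $h_{\mu'}$, where
$w\mu'=w_\mu\mu$ and $w<w_\mu$}\bigr).
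\end{equation}
A permutation which makes $\mu'$ standard must reverse each inversion of the
first kind, and either the initial or the final ends of each inversion of the
second kind. Hence $\ell(\mu')\le\ell(w)<\ell(\mu)$ in \eqref{eq:tri}, and the
system $(d_\mu)_\mu$ is triangular.

\begin{df}
Let $V(\nu)$ be the set of $h\in W(\nu)$, supported on perfect matchings, such
that $(gh)_\mu\in\kk[\mu]$ for all $g\in\bR$ and all standard $\mu$. Put
$V(X)=V(\nu)\cap W(X)$.
\end{df}

\begin{prop}\label{prop:basis}
The $d_\mu$ give an isomorphism $V(X)\simeq\bigoplus_{\mu\subset\Gamma}\kk[\mu]$,
the sum being over perfect matchings.
\end{prop}

\begin{proof}
Suppose first that $\Gamma$ contains all edges. By triangularity, it suffices
to show that a vector $h$ for which all the $d_\mu h$ are polynomials lies in
$V(\nu)$. Fix the places joined by a standard matching $\mu_0$. Let $B\subset\bR$
be the span of the elements $f(x)\tau_u\tau_ve(\nu)$, with $f$ a polynomial and
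$u,v$ as above. Then $(gh)_{\mu_0}$ is a polynomial for $g\in B$, and $B$ is
stable under the $\tau$'s acting on initial places. By the basis theorem for
$R$, every element of $\bR e(\nu)$ is a sum of elements
$\tau'_1\cdots\tau'_kg$, where $g\in B$ and the $\tau'_j$ act on final places.

We use induction on $k$. Put $h'=\tau'_2\cdots\tau'_kgh$, and let $\tau''$
cross the two partners of the places crossed by $\tau'_1$. Since $\tau''$
commutes with the $\tau'_j$, both $h'_{\mu_0}$ and $(\tau''h')_{\mu_0}$ are
polynomials whenever they are defined. If the two colours differ, then
$(\tau_1'h')_{\mu_0}=(\tau''h')_{\mu_0}$ after exchanging two variables. If
they agree, let $z,z'$ be the variables of the two initial places, in this
order, and let $s$ exchange them. Then
\[
(\tau''h')_{\mu_0}=s\bigl((\tau_1'h')_{\mu_0}\bigr)
+\frac{s(h'_{\mu_0})-h'_{\mu_0}}{z-z'}.
\]
In both cases $(\tau_1'h')_{\mu_0}$ is a polynomial.

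For general $\Gamma$, it remains to show that $\mu\not\subset\Gamma$ implies
$\mu'\not\subset\Gamma$ for the $\mu'$ in \eqref{eq:tri}. For then, by
triangularity, the $h_\mu$ with $\mu\not\subset\Gamma$ all vanish if and only if
the corresponding $d_\mu h$ do. Let $(p,r)\in\mu\setminus\Gamma$, with $p$ of
level $n$ and $r$ the $k$-th final end of level $n+1$. Under $w_\mu$, the first
$k$ places of level $n+1$ come from positions $\le r$, and one of the last $k$
places of level $n$ comes from a position $\ge p$. By the tableau criterion for
the Bruhat order, the same holds for every $w\le w_\mu$. So $\mu'$ has a chord
$(p',r')$ with $p'\ge p$ and $r'\le r$, and this chord is not in $\Gamma$.
\end{proof}

\begin{prop}\label{prop:exact}
If a corner $e$ of $X$ is a chord, there is an exact sequence
\[
0\longrightarrow V(X-e)\xrightarrow{\ \iota\ }V(X)\xrightarrow{\ \epsilon_e\ }
V(X/e)[z]\longrightarrow0.
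\]
\end{prop}

\begin{proof}
The map $\epsilon_{e_0}$ in \eqref{eq:cap} commutes with the action of $\bR$ on
the remaining positions, and adding $e_0$ to a standard matching gives a
standard matching. Hence all the $d_\mu\epsilon_eh$ are polynomials for
$h\in V(X)$. By Proposition~\ref{prop:basis} and triangularity over $\kk(z)$,
we get $\epsilon_eh\in V(X/e)[z]$. The kernel of $\epsilon_e$ is clearly
$V(X-e)$.

Let $e=(p,r)\in\mu\subset\Gamma$. No chord $(p',r')$ of $\mu$ has $p'>p$ and
$r'<r$. So the inversions of $\mu$ involving $e$ correspond bijectively to the
positions $p'>p$ and $r'<r$, and $\zeta_\mu=\zeta_e\,\zeta_{\mu\setminus\{e\}}$.
Now $d_\mu$ and $\epsilon_e$ are homogeneous, of degrees $\deg\zeta_\mu$ and
$\deg\zeta_e$. By Proposition~\ref{prop:basis}, the image of $\epsilon_e$ has
the same graded dimension as its target.
\end{proof}

\subsection{The category $\cP$}

For a sequence of letters $\mathbf a=(a_1,\dots,a_m)$, consider the composites
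of elementary operators from $X$ to $Y$ with $m$ contractions. Name their
variables $z_1,\dots,z_m$ in any way such that $z_k$ belongs to a chord of type
$a_k$. Let $O_{\mathbf a}(X,Y)$ be the span of these operators over
$\kk[z]=\kk[z_1,\dots,z_m]$. Each element $d$ of it has the form
\begin{equation}\label{eq:shape}
(dh)_\pi=\sum_\sigma f_\sigma\cdot\sigma(h_{\sigma^{-1}\pi}).
\end{equation}
Here $\sigma$ consists of $m$ numbered disjoint chords in $\Gamma_X$ and a
letter-preserving bijection from the other positions of $X$ to those of $Y$.
The matching $\sigma^{-1}\pi$ includes the $m$ chords, and the rational
functions $f_\sigma$ do not depend on $\pi$. Taking $\pi=\emptyset$ and using the
linear independence of field embeddings, we see that $d$ determines the
$f_\sigma$.

Let $\kk[z]^\vee$ be the graded dual of $\kk[z]$. Define
\[
\HOM(X,Y)=\Bigl(\bigoplus_{\mathbf a}\kk[z]^\vee\otimes_{\kk[z]}
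O_{\mathbf a}(X,Y)\Bigr)\Big/(\text{renumbering of the variables}),
\]
with composition $(\xi'\otimes d')(\xi\otimes d)=(\xi\otimes\xi')\otimes d'd$.
By Proposition~\ref{prop:exact}, $V$ is a functor on this category:
$\xi\otimes d$ acts by $d$ followed by $\xi$.

An elementary operator on $X$ gives one on $AXB$. For $d$ as in
\eqref{eq:shape}, with $a_k$ of level $n_k$, the effect is to multiply every
$f_\sigma$ by
\begin{equation}\label{eq:context}
\prod_k\ \prod_{p\in A\text{ of level }n_k+1}\zeta(x_p,z_k)
\prod_{p\in B\text{ of level }n_k}\zeta(z_k,x_p).
\end{equation}
So $A\,d\,B$ is well defined. Let $d'$ go from $X'$ to $Y'$, with variables
$z'_l$ and levels $n'_l$. In both composites $(Yd')(dX')$ and $(dY')(Xd')$, the
extra factor is the product of \eqref{eq:context} for $dY'$, of
\eqref{eq:context} for $Yd'$, and of the $\zeta(z_k,z'_l)$ with
$n_k\in\{n'_l,n'_l+1\}$. Hence the two composites agree, and we obtain a
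monoidal category.

We now grade it. Let $\mathsf c$ be the bilinear form on $\mathsf Q$ with
$2\mathsf c(\al_i,\al_j)=\deg\zeta_{i,j}$, so that
$\mathsf c(\al,\al')+\mathsf c(\al',\al)=-(\al,\al')$. For boards $X,X'$ with
weights $\beta,\beta'$ and third entries $\kappa,\kappa'$, put
\begin{align*}
\mathrm H(X,X')&=\sum_{n\le n'}(-1)^{n+n'}\mathsf c(\beta_n,\beta'_{n'})
-\sum_{n>n'}(-1)^{n+n'}\mathsf c(\beta_n,\beta'_{n'})&&\text{in (B)},\\
\mathrm H(X,X')&=\sum_n\mathsf c(\beta_n,\beta_n')
-\mathsf c(\kappa,\beta'_0-\beta'_1)+\mathsf c(\beta_0-\beta_1,\kappa')
&&\text{in (U)}.
\end{align*}
Set $X\circ X'=q^{\mathrm H(X,X')}XX'$, and give $\xi\otimes d$ the degree
$\deg\xi+\deg d+\sum_k\mathrm H(a_k,a_k^+)$. Contracting a chord of type $(i,n)$
in $X$ lowers $\mathrm H(X,X')$ by $2\mathsf c(\al_i,\beta'_n)$ and lowers
$\mathrm H(X',X)$ by $2\mathsf c(\beta'_{n+1},\al_i)$. By \eqref{eq:context},
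the product $\circ$ therefore respects degrees. Moreover
$\tau\colon(i,n)\circ(j,n)\to(j,n)\circ(i,n)$ has its usual degree
$-(\al_i,\al_j)$, and the contraction
$\epsilon_a\colon a\circ a^+\to\K_a[z]$ has degree $0$.

Let $\cP$ be the graded monoidal category obtained by adding grading shifts,
finite direct sums and direct summands.

\begin{thm}\label{thm:hom}
For every board $X$,
\[
\bigoplus_{\kappa\in\mathsf G}\HOM_\cP(X,\K_\kappa)
=\bigoplus_{\mu\subset\Gamma}\kk[\mu]^\vee\otimes d_\mu .
\]
This space is the graded dual of $V(X)$, functorially in $X$.
\end{thm}

\begin{proof}
Each $d_\mu$ is a composite of elementary operators: add all the missing
edges, apply $\tau_u\tau_v$, and contract the chords starting from the innermost
ones. By \eqref{eq:tri} and \eqref{eq:shape}, the space
$\kk(z)\otimes\bigoplus_\kappa O_{\mathbf a}(X,\K_\kappa)$ has as a basis the maps
$h\mapsto h_\mu$, for the numbered perfect matchings $\mu\subset\Gamma$ of type
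$\mathbf a$.

A homogeneous linear form on the left-hand side is the same as a homogeneous
family of $\kk[z]$-linear maps $O_{\mathbf a}(X,\K_\kappa)\to\kk[z]$ compatible
with renumbering. Extending scalars to $\kk(z)$, we see that such a family is
the evaluation at a unique $h\in W(X)$ supported on perfect matchings. By
Propositions~\ref{prop:basis} and~\ref{prop:exact}, its values are polynomials
exactly when $h\in V(X)$. Proposition~\ref{prop:basis} gives the rest.
\end{proof}

\section{Localizations}

\subsection{The category $\cT$}

For a board $X$, let $X\{p\}\in\mathrm K^b(\cP)$ be the cone of $x_p$, and let
$L(X)$ be the Koszul complex of all the dots. Then
$L(X)\circ L(Y)\simeq L(X\circ Y)$. We write $L_a=L(a)$. For a corner $e=(p,r)$
which is a chord, let $\epsilon_e^0\colon X\to X/e$ be $\epsilon_e$ followed by
$z\mapsto0$. Let $C_e(X)$ be the total complex of
\[
(X-e)\{p\}\xrightarrow{\ \iota\ }X\{p\}\xrightarrow{\ \epsilon_e^0\ }X/e.
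\]
The thick subcategory generated by the $C_e(X)$ is a two-sided ideal, since
corners remain corners in products.

\begin{df}
Let $\cT^{\mathrm{big}}$ be the idempotent completion of the quotient of
$\mathrm K^b(\cP)$ by this ideal. Let $\cT_l$ be its thick subcategory generated
by the $L(X)$ with $|X|\le l$, and put $\cT=\bigcup_l\cT_l$.
\end{df}

By Theorem~\ref{thm:hom} and Proposition~\ref{prop:exact}, there is no nonzero
morphism from $C_e(X)$ to a shift of $\K_\kappa$ in $\mathrm K^b(\cP)$. Therefore
\begin{equation}\label{eq:local}
\HOM_{\cT^{\mathrm{big}}}(Z,\K_\kappa[k])=\HOM_{\mathrm K^b(\cP)}(Z,\K_\kappa[k])
\qquad\text{for all $Z\in\mathrm K^b(\cP)$}.
\end{equation}
The dots other than $x_p$ act on $C_e(X)$, with $x_r$ acting by zero on $X/e$.
Taking their cones gives a distinguished triangle
\begin{equation}\label{eq:triangle}
L(X-e)\longrightarrow L(X)\longrightarrow
L(X/e)\oplus q_i^2L(X/e)[1]\xrightarrow{\ +1\ },
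\end{equation}
where $i$ is the colour of $e$. If a corner $e$ is not a chord, then
$X-e\simeq X$. So, modulo $\cT_{|X|-1}$, the object $L(X)$ does not depend on
$\Gamma$. It follows that $\cT_l$ is generated by the $L(X)$ with $X$ a
monomial, and also by those with $\Gamma=\emptyset$.

\subsection{Duals}

The next proof adapts that of \cite[Proposition 4.11]{Loc1}.

\begin{prop}\label{prop:dual}
The morphism $L_a\circ L_{a^+}\to\K_a$ induced by $\epsilon_a^0$ identifies
$L_{a^+}\circ\K_a^{-1}$ with $\D L_a$. The category $\cT$ is rigid, and $\D$
restricts to an anti-autoequivalence of each $\cT_l$.
\end{prop}

\begin{proof}
Let $R'$ be the quiver Hecke algebra of type $A_2$ with $Q_{1,2}=u-v$. Given a
word in $1,2$, read $1$ as $a$ and $2$ as $a^+$, and take the edges from each
$a$ to each later $a^+$. This is a board. The operators $x,\tau,\iota,\iota'$ are
given by the formulas of the polynomial representation of $R'$. Using
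projective resolutions, we obtain a functor
$\Theta\colon R'\gmod\to\cT^{\mathrm{big}}$. The inclusions $\iota$ give natural
and associative morphisms $\theta_{M,N}\colon\Theta(M\circ N)\to\Theta M\circ\Theta N$.
They are identities if $M=L(1)$ or $N=L(2)$.

Let $C$ be the one-dimensional module $L(1)\nabla L(2)$. It is resolved by the
cone of $P_{21}\{p\}\to P_{12}\{p\}$, where $p$ is the position of $1$. By the
definition of $\cT^{\mathrm{big}}$, contraction gives isomorphisms
\[
\Theta C\simeq\K_a,\qquad\Theta(C\circ L(1))\simeq\K_a\circ L_a,\qquad
\Theta(L(2)\circ C)\simeq L_{a^+}\circ\K_a.
\]
They are compatible with $\theta$, since $\zeta_e$ does not depend on $\Gamma$.
Hence $\theta_{C,L(1)}$ and $\theta_{L(2),C}$ are invertible too.

Consider the surjection $L(1)\circ L(2)\to C$ and the injection
$C\to L(2)\circ L(1)$. The induced maps $L(1)\circ C\to C\circ L(1)$ and
$C\circ L(2)\to L(2)\circ C$ are nonzero by \cite[Lemma 3.1.5]{KKKO}. They are
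isomorphisms, because these modules are simple. Applying $\Theta$ and $\theta$,
we get morphisms $L_a\circ L_{a^+}\to\K_a$ and $\K_a\to L_{a^+}\circ L_a$ whose
two composites are invertible. The invertible object $\K_a$ commutes with all
objects and morphisms up to a grading shift, so multiplying by $\K_a^{-1}$ gives
a quasi-adjunction. Thus every $L_a$ has both duals, and the remaining
assertions follow from \S\ref{sec:mon}.
\end{proof}

\subsection{Standard functors}

On boards with $\Gamma=\emptyset$, all the $\tau$'s are allowed. So
$P_\nu\mapsto(\nu,\emptyset,\kappa)$, with suitable grading shifts, defines a
functor $\Delta\colon\mathrm K^b(\bR(\beta)\proj)\to\cT^{\mathrm{big}}$ for each
$\kappa$. Put $\cS_l=\bigoplus_{\beta,\kappa}\cS(\beta)$, where $\beta$ has total
height $l$ and $\kappa\in\mathsf G$. For $\kappa=0$ and weights supported in one
level $n$, we get a monoidal functor $\Delta_n$ on $\mathrm K^b(R\proj)$.

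\begin{thm}\label{thm:strata}
The functor $\Delta\colon\cS_l\to\cT_l$ is fully faithful, and its image is the
left orthogonal of $\cT_{l-1}$. We have $\cT_l/\cT_{l-1}\simeq\cS_l$. The
quotient functor has the left adjoint $\Delta$ and also a right adjoint.
\end{thm}

\begin{proof}
Let $X=(\nu,\emptyset,\kappa)$ with $|\nu|=l$, and let
$Y=b_1\cdots b_m\K_{\kappa'}$ be a monomial with $m\le l$ and multiword $\nu'$.
Put $Y^+=b_m^+\cdots b_1^+$ and $\K=\K_{\kappa'}\K_{b_1}\cdots\K_{b_m}$. By
Proposition~\ref{prop:dual} and \eqref{eq:local},
\begin{equation}\label{eq:XY}
\HOM(X,L(Y)[k])=\HOM_{\mathrm K^b(\cP)}\bigl(X\circ L(Y^+),\K[k]\bigr).
\end{equation}
In a perfect matching contained in the board $XY^+$, every position of $X$ is
the initial end of a chord going to $Y^+$. By Theorem~\ref{thm:hom},
\eqref{eq:XY} vanishes unless $\nu$ and $\nu'$ have the same weight and
$\kappa=\kappa'$. In particular, there is no nonzero morphism from $X$ to
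$\cT_{l-1}$.

Suppose that the weights agree and $\kappa=\kappa'$. The matchings $\mu$ then
correspond to the permutations $u$ carrying $\nu$ to $\nu'$. In $w_\mu=uv$, the
shuffle $v$ moves all of $Y^+$ past $X$, and only the leading term of $\tau_v$
contributes to $d_\mu$. Its coefficient is symmetric in the variables of $X$. On
$\mu$ it equals $\prod\zeta(z_j,z_{j'})$, over the pairs $(j,j')$ for which $b_j$
and $b_{j'}^+$ have the same level. By \eqref{eq:context}, this is also the
coefficient of the composite $\epsilon_Y\colon YY^+\to\K[z]$ of the $l$ nested
contractions. Hence
\[
d_\mu=\epsilon_Y\,\bigl((\iota\tau_u)\circ\id_{Y^+}\bigr).
\]
So the dots of $Y^+$ act on $\HOM(XY^+,\K)=\bigoplus_\mu\kk[z]^\vee\otimes d_\mu$
as $z_1,\dots,z_l$. The Koszul cohomology of $\kk[z]^\vee$ is $\kk$, in degree
zero. Thus \eqref{eq:XY} vanishes for $k\ne0$, and for $k=0$ it has the basis
$X\xrightarrow{\iota\tau_u}Y\to L(Y)$.

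The $\tau_u$ also give a basis of $\HOM(P_\nu,L_{\nu'})$. Hence the composite
\[
\HOM(P_\nu,L_{\nu'}[k])\to\HOM(X,\Delta L_{\nu'}[k])\to\HOM(X,L(Y)[k])
\]
is bijective. The second map is bijective because the cone of
$\Delta L_{\nu'}\to L(Y)$ lies in $\cT_{l-1}$. It follows that $\Delta$ is fully
faithful on $\cS_l$.

The subcategories $\Delta\cS_l$ and $\cT_{l-1}$ are idempotent complete and
generate $\cT_l$, so they form a semiorthogonal decomposition. Applying $\D$
gives one in the opposite order, and hence the right adjoint.
\end{proof}

\begin{prop}\label{prop:K}
There is an injective algebra homomorphism $\bA\to K_q(\cT)$ with
$y_a\mapsto[L_a]$ and $t_\kappa\mapsto[\K_\kappa]$. It is bijective in finite type.
\end{prop}

\begin{proof}
The commutation relations follow from the formula for $\mathrm H$ and from
\eqref{eq:triangle} for $X=a\circ a^+$. For the Serre relations, let $Z$ be the
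centre of $R(\beta)$. The additive functor $P\mapsto P\otimes_Z\kk$ sends
$[P_\nu]$ to $[L_\nu]$ times a nonzero scalar depending only on $\beta$. So the
linear relations among the $[P_\nu]$ hold among the $[L_\nu]$ in
$K_q(\cS(\beta))$, and we apply $\Delta_n$.

Filter $\bA$ by the degree in the $y_a$. By Theorem~\ref{thm:strata},
$K(\cT_l)=K(\cT_{l-1})\oplus K(\cS_l)$. Consider the maps
\[
\bigoplus_{\beta,\kappa}\bigotimes_nU_q^+(\g)_{\beta_n}\longrightarrow
\bA_l/\bA_{l-1}\longrightarrow K_q(\cS_l)\longrightarrow
\bigoplus_{\beta,\kappa}K_q(\bR(\beta)\proj).
\]
The first is surjective by the commutation relations. The composite is the
isomorphism of \cite{KL,R}, up to a nonzero scalar on each summand. So the
second map is injective. In finite type it is bijective, since by
Lemma~\ref{lem:gen} the spaces $K_q(\cS(\beta))$ and $K_q(\bR(\beta)\proj)$ have
the same dimension.
\end{proof}

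\subsection{The abelian categories}

From now on $\g$ is of finite type. By Theorem~\ref{thm:strata} and
\cite[1.4.10]{BBD}, there is a unique $t$-structure on each $\cT_l$ for which
$\cT_{l-1}\to\cT_l\to\cS_l$ are $t$-exact. Together they give a bounded
$t$-structure on $\cT$. Its heart is denoted by $\cU$ in case (U) and by $\hC$
in case (B).

\begin{thm}\label{thm:main}
Let $\mathscr C$ be $\cU$ or $\hC$.
\begin{enumerate}[\rm(i)]
\item $\mathscr C$ is a rigid abelian monoidal category with exact tensor
product. Its unit is simple and its objects have finite length.
\item The functors $\Delta\colon\bR(\beta)\gmod\to\mathscr C$ are exact and
fully faithful. If $M$ is simple, then $\Delta M$ has a simple head. As
$(\beta,\kappa,M)$ varies, every simple object of $\mathscr C$ arises once in
this way.
\item $\Delta_0$ identifies $R\gmod$ with a monoidal Serre subcategory of
$\mathscr C$.
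\item $K_q(\cU)\simeq U_q(\g)$ and $K_q(\hC)\simeq\hA$.
\end{enumerate}
\end{thm}

\begin{proof}
The anti-autoequivalence of $\cS_l$ induced by $\D$ permutes the objects
$L_\nu$. By Lemma~\ref{lem:gen} it exchanges $\cS_l^{\le0}$ and $\cS_l^{\ge0}$. By
the uniqueness of the glued $t$-structure, $\D$ exchanges $\cT^{\le0}$ and
$\cT^{\ge0}$.

By construction, $\cT^{\le0}$ is generated under extensions by the
$\Delta\cS_l^{\le0}$. Lemma~\ref{lem:gen} and \eqref{eq:triangle} give
\begin{equation}\label{eq:aisle}
\cT^{\le0}=\langle L(X)[k]\mid X\text{ a board},\ k\ge0\rangle.
\end{equation}
Hence $\cT^{\le0}$ is stable under $\circ$. By duality, so is $\cT^{\ge0}$. Thus
the heart is a rigid monoidal category, and $\circ$ is exact on it. It contains
$L(X)$ for every monomial $X$, because $L(X)$ and $\D L(X)$ both lie in
$\cT^{\le0}$.

We claim that $L(X)\in\cT^{\ge0}$ whenever $X$ is obtained from a monomial by
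removing edges. This class of boards is stable under $X\mapsto X/e$. By
\eqref{eq:triangle}, $L(X-e)$ is an extension of $L(X)$ by
$L(X/e)[-1]\oplus L(X/e)$. The claim follows by induction on $|X|$ and on the
number of removed edges. In particular $\Delta L_\nu\in\cT^{\ge0}$, so $\Delta$ is
$t$-exact by Lemma~\ref{lem:gen}.

By \cite[1.4.23--1.4.26]{BBD}, the simple objects of the heart of $\cT_l$ are
those of the heart of $\cT_{l-1}$ and the intermediate extensions of the simple
modules $M$. The latter is the only simple quotient of $\Delta M$, and the kernel
lies in $\cT_{l-1}$. By induction on $l$, this proves (ii) and the finiteness of
lengths.

For a module $M$ of height $l$, the object $\D\Delta_0M$ lies in $\Delta\cS_l$,
since this holds for $M=L_\nu$. So $\Delta_0M$ has no nonzero subobject in
$\cT_{l-1}$, and it is simple if $M$ is. The image of $\Delta_0$ is closed under
extensions by Theorem~\ref{thm:strata}. This gives (iii), and (iv) is
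Proposition~\ref{prop:K}.
\end{proof}

\begin{cor}
In every finite type, the simple objects of $\cU$ and $\hC$, taken up to
grading shift, give bases of $U_q(\g)$ and $\hA$ with structure constants in
$\Z_{\ge0}[q^{\pm1}]$.
\end{cor}

\begin{ex}
Take $\g=\mathfrak{sl}_2$ in case (U), and write $E=L_{i,0}$, $F=L_{i,1}$,
$\K=\K_{\al_i}$ and $S=\Delta(L(i)\boxtimes L(i))$. Then \eqref{eq:triangle}
gives exact sequences
\[
0\to q^2\K\to S\to E\circ F\to\K\to0,\qquad
0\to q^2\K^{-1}\to S\to F\circ E\to\K^{-1}\to0.
\]
They categorify the commutator relation. The class of
$S/(q^2\K\oplus q^2\K^{-1})$ is a multiple of the Casimir element.
\end{ex}

\begin{rem}\label{rem:ungraded}
One may forget the grading, taking $\HOM$ as the space of morphisms in $\cP$ and
replacing $R\gmod$ by the finite-dimensional modules on which the dots are
nilpotent. The results of this section and the next hold with the same proofs.
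The ungraded form of $\hC$ is denoted by $\hC^{\mathrm u}$.
\end{rem}

\section{Affinizations and duality functors}

In the rest of the paper we are in case (B), and we regard $R\gmod$ as a
subcategory of $\hC$.

\subsection{Rigid duality data}

Let $P_{a,b}(u,v)$ be $\zeta_{i,j}(u,v)$ if $a,b$ have the same level and
different colours $i,j$. Let it be $u-v$ if $b=a^+$, and $1$ in all other cases.
Put $\hQ_{a,b}(u,v)=P_{a,b}(u,v)P_{b,a}(v,u)$. In $\cP$ there is a morphism
$\varphi_{a,b}\colon a\circ b\to b\circ a$ which multiplies by $P_{a,b}$ and
exchanges the two letters. It is one of $\tau$, $\iota$, $\iota'$ and $\id$ for
$a\ne b$, and $\varphi_{a,a}=1+(x_1-x_2)\tau$.

Let $\cE$ be a rigid abelian monoidal category over $\kk$, with simple unit and
objects of finite length. An \emph{affine object} is a pro-object
$\hM\in\Pro(\cE)$ with an injective endomorphism $z$ such that
$M=\hM/z\hM$ lies in $\cE$ and $\hM=\varprojlim\hM/z^\ell\h M$. It has left and
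right duals over $\kk[z]$ (\cite[\S5]{Aff}), and we write
$\epsilon\colon\hM\circ\D\hM\to\one[z]$ for the evaluation. Polynomial rings are
completed where necessary. A product of affine objects is flat over the ring of
its variables.

\begin{df}\label{def:datum}
A \emph{rigid duality datum} $\mathsf M$ in $\cE$ consists of nonzero affine
objects $\hM_a$ with $\hM_{a^+}=\D\hM_a$, and of morphisms
$\varphi_{a,b}\colon\hM_a\circ\hM_b\to\hM_b\circ\hM_a$ commuting with the
variables $z$ of $\hM_a$ and $w$ of $\hM_b$, such that:
\begin{enumerate}[(a)]
\item the $\varphi_{a,b}$ satisfy the Yang--Baxter equation;
\item $\varphi_{b,a}\varphi_{a,b}=\hQ_{a,b}(z,w)$;
\item $\varphi_{a,a}\equiv\id$ modulo $z-w$;
\item $(\id\circ\epsilon)(\varphi_{a,b}\circ\id)
=(\epsilon\circ\id)(\id\circ\varphi_{b,a^+})$ on $\hM_a\circ\hM_b\circ\hM_{a^+}$.
\end{enumerate}
If $\cE$ is graded, the variables and the $\varphi_{a,b}$ are required to have
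the same degrees as in $\cP$.
\end{df}

These relations hold in $\cP$. For (d), the two coefficients are
$P_{a,b}(z,w)$ and $P_{b,a^+}(w,z)$ times the factors \eqref{eq:context}. They
agree when $b$ has another colour than $a$ by the definition of $P$, and
otherwise because $(w-z)\zeta_{i,i}(z,w)=1$. Let $\hL_a$ be the pro-object formed
by the cones of $x^\ell$ on $a$. By Proposition~\ref{prop:dual} and Nakayama's
lemma, $\hL_{a^+}=\D\hL_a$. So the $\hL_a$ form a rigid duality datum
$\mathsf L$ in $\hC$.

Relation (d) says that $\varphi_{b,a^+}$ is the \emph{mate} of $\varphi_{a,b}$
under duality. Taking mates is a $\kk[z,w]$-linear bijection, and doing it twice
is applying $\D$. By (b) and (d), a datum is determined by its part of level
$0$, and it suffices to check the degrees there.

\begin{lem}\label{lem:norm}
Let $\hM_a$ be nonzero affine objects with $\hM_{a^+}=\D\hM_a$. Suppose that the
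$\kk[z,w]$-linear morphisms $\hM_a\circ\hM_b\to\hM_b\circ\hM_a$ form a free
module of rank one. Suppose that generators can be chosen which satisfy
{\rm(a)} and {\rm(c)}, and satisfy {\rm(b)} exactly for $a=b$ and up to a unit
for $a\ne b$. Then generators can be chosen which satisfy {\rm(a)--(d)}.
\end{lem}

\begin{proof}
Multiplying by units preserves (a). Arrange (b) in level $0$. For $b$ of level
$0$ and $a$ of level $n\ge0$, define inductively $\varphi_{b,a^+}$ as the mate of
$\varphi_{a,b}$, and $\varphi_{a^+,b}$ by (b). Extend to all pairs by
$\varphi_{a^+,b^+}=\D\varphi_{a,b}$. Then (b) and (c) hold, and (d) holds when the
level of $a$ is at least that of $b$. Otherwise write $b=c^+$. Then
$\varphi_{a,b}$ is the mate of $\varphi_{c,a}$, so its own mate is
$\D\varphi_{c,a}=\varphi_{b,a^+}$.
\end{proof}

\subsection{Duality functors}

\begin{prop}\label{prop:SW}
A rigid duality datum $\mathsf M$ gives an exact monoidal functor
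$F_{\mathsf M}\colon\hC\to\cE$ with $F_{\mathsf M}(\mathsf L)\simeq\mathsf M$.
For an exact monoidal functor $H\colon\cE\to\cE'$, we have
$HF_{\mathsf M}\simeq F_{H(\mathsf M)}$.
\end{prop}

\begin{proof}
We first show that the following sequence is exact:
\begin{equation}\label{eq:boson}
0\to\hM_{a^+}\circ\hM_a\xrightarrow{\ \varphi_{a^+,a}\ }\hM_a\circ\hM_{a^+}
\xrightarrow{\ \epsilon\ }\one[z]\to0.
\end{equation}
By (b), $\varphi_{a^+,a}$ is injective, and its image is the kernel of
$\varphi_{a,a^+}$ followed by reduction modulo $z-w$. By (c) and (d), this
composite is $\epsilon$ followed by the coevaluation. Since $\one$ is simple,
$\epsilon$ is surjective and the coevaluation is injective. This proves
\eqref{eq:boson}.

A board is the same as a shuffle of $\nu^n$ with $\nu^{n+1}$ for every $n$, with
$p$ before $r$ when $(p,r)\in\Gamma$. As the levels are indexed by $\Z$, we can
insert them one at a time and merge these shuffles into a single word. Two
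positions on which an elementary operator acts can be kept adjacent in the
process. Two such words differ by exchanges of letters in distant levels. Thus
every board is a monomial, and the operators are generated by the dots, the
$\varphi_{a,b}$, the $\tau$ on $a\circ a$, and the $\epsilon_a$. We send
$a_1\circ\dots\circ a_l$ to $\hM_{a_1}\circ\dots\circ\hM_{a_l}$. The generators
have evident images, that of $\tau$ being $(x_1-x_2)^{-1}(\varphi_{a,a}-1)$.

We must check the linear relations in $O_{\mathbf a}(X,Y)$. Let $\sigma$ be a
permutation carrying $X$ to $Ya_1a_1^+\cdots a_ma_m^+$, and put
\[
e_\sigma=(\id_Y\circ\epsilon_{a_1}\circ\dots\circ\epsilon_{a_m})\,\varphi_\sigma.
\]
If $\sigma$ reverses one of the $m$ pairs, then $e_\sigma=0$, because
$\epsilon\varphi_{a^+,a}=0$. The other $e_\sigma$ are linearly independent in
$\cP$ over the polynomials in the variables of $Y$ and in $z$, by
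\eqref{eq:shape}.

After multiplication by a nonzero polynomial in these variables, every
composite of generators is a combination of the $e_\sigma$. To see this, compose
$e_\sigma$ with one more generator on the right. For a dot this is clear, and for
a $\varphi$ it follows from (a) and (b). For a $\tau$ we use
$(x_p-x_{p'})\tau=\varphi-1$; the factor $x_p-x_{p'}$ stays nonzero because equal
letters are never contracted together. A contraction can be moved past a letter,
and hence into its prescribed place, by the identity
\[
\hQ_{a^+,b}(z,w)\,(\epsilon_a\circ\id_b)
=(\id_b\circ\epsilon_a)(\varphi_{a,b}\circ\id)(\id\circ\varphi_{a^+,b}),
\]
which follows from (b) and (d). This reduction is the same in $\cP$ and in
$\Pro(\cE)$. So a relation in $\cP$ holds in $\Pro(\cE)$ after multiplication by
a nonzero polynomial, and by flatness it holds as it stands.

We obtain a monoidal functor $\cP\to\Pro(\cE)$. By \eqref{eq:boson} it makes the
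$C_e(X)$ acyclic, so it induces a monoidal functor
$F_{\mathsf M}\colon\cT\to\mathrm D^b(\Pro(\cE))$. This sends $L(a_1\cdots a_l)$
to $M_{a_1}\circ\dots\circ M_{a_l}\in\cE$. By \eqref{eq:aisle} and its dual, it is
$t$-exact and maps $\hC$ into $\cE$. The two remaining assertions are clear from
the construction.
\end{proof}

\begin{lem}\label{lem:ff}
Let $\mathcal X$ be a family of objects $\Delta M$, with $M$ a module of nonzero
weight, such that
$\cT^{\le0}=\langle Z[k]\mid Z\in\mathcal X\cup\{\one\},\ k\ge0\rangle$. Assume
that in $\cE$ we have $\HOM(\one,\one)=\kk$, $\EXT^1(\one,\one)=0$ and
\[
\HOM(F_{\mathsf M}Z,\one)=\EXT^1(F_{\mathsf M}Z,\one)=0\qquad(Z\in\mathcal X).
\]
Then $F_{\mathsf M}$ is fully faithful and its image is closed under extensions.
\end{lem}

\begin{proof}
Consider the $Z\in\cT$ for which
$\HOM(Z,\one[k])\to\HOM(F_{\mathsf M}Z,\one[k])$ is bijective for $k\le1$ and
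injective for $k=2$. They form a class closed under summands and $[1]$, and under
extensions by the five lemma. By Theorem~\ref{thm:strata} this class contains
$\mathcal X$ and $\one$, and hence all of $\hC$. Taking $Z=Z_1\circ\D Z_2$ shows
that $F_{\mathsf M}$ is bijective on $\Hom(Z_1,Z_2)$ and on $\Ext^1(Z_1,Z_2)$.
\end{proof}

\begin{thm}\label{thm:univ}
The assignments $\mathsf M\mapsto F_{\mathsf M}$ and $H\mapsto H(\mathsf L)$ are
inverse bijections between the isomorphism classes of rigid duality data in $\cE$
and those of exact monoidal functors $\hC\to\cE$. In particular, such a functor
is determined by its restriction to $R\gmod$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:SW}, it suffices to prove $F_{\mathsf L}\simeq\id$. The
functor $F_{\mathsf L}$ fixes the objects $L(X)$. So it is the identity on
$K(\hC)$ and fixes every simple object. By Lemma~\ref{lem:ff}, applied to the
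$\Delta L_\nu$, it is an equivalence. Finally
$F_{\mathsf L}F_{\mathsf L}\simeq F_{F_{\mathsf L}(\mathsf L)}\simeq F_{\mathsf L}$,
whence $F_{\mathsf L}\simeq\id$.
\end{proof}

\section{Braid symmetries}

In this section $\g$ is simple and $\kk$ is algebraically closed. We adjoin a
square root $q^{1/2}$ of the grading shift.

\subsection{R-matrices}

An \emph{affinization} of a simple $R$-module $M$ is a graded lift $\hM$, free
over $\kk[z]$, on which the product $\mathfrak p_i$ of all dots of colour $i$ is
nonzero for every $i$. If $M$ and $N$ are real simple modules with affinizations,
then $\HOM(M\circ N,N\circ M)$ is one-dimensional (\cite{KP},
\cite[Proposition 3.13]{Loc1}). Let $\Lambda(M,N)$ be its degree, and put
\[
2\mathfrak d(M,N)=\Lambda(M,N)+\Lambda(N,M),\qquad
2\tLa(M,N)=\Lambda(M,N)+(\wt M,\wt N).
\]

\begin{lem}\label{lem:R}
For such $M,N$, let $X=\D^m\hM$ and $Y=\D^n\hN$, with variables $z$ and $w$. The
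$\kk[z,w]$-linear morphisms $X\circ Y\to Y\circ X$ form a free module with one
generator $\rr_{X,Y}$. These generators satisfy the Yang--Baxter equation. The
composite $\rr_{Y,X}\rr_{X,Y}$ is a homogeneous polynomial divisible neither by
$z$ nor by $w$. Its degree is $2\mathfrak d(M,N)$ if $m=n$, is $2\tLa(M,N)$ if
$m=n+1$, and is $0$ if $|m-n|\ge2$.
\end{lem}

\begin{proof}
The functor $\D$ maps the image of $\Delta_n$ onto that of $\Delta_{n+1}$. It
preserves the natural endomorphisms $\mathfrak p_i$, since they are multiplicative
and this holds for the $\hL_a$. So $X=\Delta_m\hM'$ and $Y=\Delta_n\hN'$ for some
affinizations $\hM'$ and $\hN'$.

The products of $\varphi$'s which exchange two words commute with the action of
$R$ on each of them (\cite[Lemma 1.5]{KKK}). They give morphisms
$\mathrm R_{X,Y}\colon X\circ Y\to Y\circ X$ satisfying the Yang--Baxter equation.
The composite $\mathrm R_{Y,X}\mathrm R_{X,Y}$ is the action of the product of the
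$\hQ(x_p,x_r)$, for $p$ in the first word and $r$ in the second. This element is
central for each factor, so it acts by some $U\in\kk[z,w]$
(\cite[Lemma 3.2]{Loc1}). Up to nonzero scalars, $U(z,0)$ and $U(0,w)$ are
monomials in the $\mathfrak p_i$, so they do not vanish.

For $m=n=0$, the module of morphisms is the kernel of a map between finite free
$\kk[z,w]$-modules. This map has a one-dimensional kernel at the origin, and a
nonzero kernel at the generic point. Hence it has constant rank, and its kernel is
free on one generator of degree $\Lambda(M,N)$. Applying $\D$ gives the case
$m=n$. For $|m-n|\ge2$, the morphism $\mathrm R_{X,Y}$ is invertible and
$X\circ Y=\Delta(\hM'\boxtimes\hN')$ has only scalar endomorphisms, so
$\mathrm R_{X,Y}$ is a generator. Its degree is $(\wt M,\wt N)$ if $n=m+2$, by the
formula for $\mathrm H$. The case $|m-n|=1$ follows by taking mates:
$\rr_{\hN,\D\hM}$ is the mate of $\rr_{\hM,\hN}$, and the mate of
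$\rr_{\D\hM,\hN}$ is $\rr_{\hN,\D^2\hM}$. This gives the stated degrees.

Finally, $\mathrm R_{X,Y}$ is a nonzero multiple of $\rr_{X,Y}$. By flatness the
$\rr_{X,Y}$ satisfy the Yang--Baxter equation, and $\rr_{Y,X}\rr_{X,Y}$ is a
polynomial dividing $U$.
\end{proof}

\subsection{Reflection functors}

The category $\hC$ is graded by $\mathsf Q$, with $L_{i,n}$ in degree
$(-1)^n\al_i$. For a bicharacter $\omega\colon\mathsf Q\times\mathsf Q\to\kk^\times$,
let $\id_\omega$ be the identity functor with its monoidal structure multiplied by
$\omega$.

\begin{lem}\label{lem:trivial}
An exact graded monoidal functor $H\colon\hC\to\hC$ which induces the identity on
$K(\hC)$ is monoidally isomorphic to some $\id_\omega$.
\end{lem}

\begin{proof}
The functor $H$ fixes the simple objects, so it preserves $R\gmod$. For
$a=(j,0)$, the object $H(\hL_a)$ is then $\kk[z]$, with the dot acting by $c_jz$
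for some $c_j\in\kk$. If $c_j=0$, then $H(\varphi_{a,a})$ is a scalar on
$(L(j)\circ L(j))[z,w]$. Its mate would factor through $\one[z,w]$ and could not
be injective, contrary to Definition~\ref{def:datum}(b). So $c_j\ne0$.

Thus in level $0$ the datum $H(\mathsf L)$ is obtained from $\mathsf L$ by dividing
the variables by the $c_j$ and multiplying each $\varphi_{j,k}$ by a scalar
$b_{j,k}$. Here $b_{j,j}=1$, and for $j\ne k$ relation (b) gives
\[
b_{j,k}b_{k,j}=c_j^{\langle h_j,\al_k\rangle}=c_k^{\langle h_k,\al_j\rangle}.
\]
Starting from a short simple root, we find $c\in\kk^\times$ with
$c_j=c^{(\al_j,\al_j)}$ for all $j$. Rescaling the isomorphism $Hq\simeq qH$ by a
scalar multiplies the images of morphisms of degree $d$ by its $d$-th power, and
does not change $H$ as a monoidal functor. So we may assume $c_j=1$. Then
$b_{j,k}=\omega(\al_j,\al_k)/\omega(\al_k,\al_j)$ for some $\omega$, and
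Theorem~\ref{thm:univ} applies.
\end{proof}

Fix $i\in I$. For $j\ne i$, let $c=-\langle h_i,\al_j\rangle$ and put
\[
M_j=L(i)^{\circ c}\,\nabla\,L(j),\qquad M_j^*=L(j)\,\nabla\,L(i)^{\circ c}.
\]
Put also $M_i=\D L(i)$ and $M_i^*=\D^{-1}L(i)$. By \cite{Braid,JLO,Sym}, there are
automorphisms $\mathbf T_i$ of $\Q(q^{1/2})\otimes\hA$ which satisfy the braid
relations and commute with the anti-automorphism induced by $\D$. For suitable
grading shifts, which we now fix, they satisfy $\mathbf T_i(y_{j,0})=[M_j]$ and
$\mathbf T_i^{-1}(y_{j,0})=[M_j^*]$ for all $j$.

\begin{thm}\label{thm:braid}
There are exact graded monoidal autoequivalences $\mathscr S_i$ of $\hC$ with
$\mathscr S_i(L(j))\simeq M_j$, and they induce the $\mathbf T_i$. The two sides
of each braid relation are isomorphic functors. They are isomorphic as monoidal
functors after one side is composed with some $\id_\omega$.
\end{thm}

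\begin{proof}
Let $j,k$ be distinct and different from $i$. The module $M_j$ is the
determinantial module of the pair of weights $(s_is_j\Lambda_j,\Lambda_j)$. It is
real, has weight $-s_i\al_j$, and has an affinization $\hM_j$ whose variable has
degree $(\al_j,\al_j)$ (\cite[Theorem 3.26]{Loc1}). Its only word is
$(i,\dots,i,j)$. If no nonzero weight occurs both as the end of a word of $M$ and
as the beginning of a word of $N$, then $\tLa(M,N)=0$
(\cite[Proposition 2.12]{Strata}). Together with \cite[Lemma 3.15]{Loc1}, this
gives
\[
\tLa(M_j,M_k)=\tLa(M_j,L(i))=0,\qquad\tLa(L(i),M_j)=-(\al_i,\al_j).
\]
Consequently $\mathfrak d(M_j,M_k)=-(\al_j,\al_k)$ and $\mathfrak d(L(i),M_j)=0$.
Also $\Lambda(M,M)=0$ for a real module $M$.

Put $\hM_i=\D\hL_{i,0}$, and $\hM_{(j,n)}=\D^n\hM_j$ for all $j\in I$. By
Lemma~\ref{lem:R} and these values, $\rr_{b,a}\rr_{a,b}$ has the same degree as
$\hQ_{a,b}$ for all letters $a,b$. In level $0$, $\rr_{j,k}$ has degree
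$-(\al_j,\al_k)$ for all $j\ne k$ in $I$.

We check the hypotheses of Lemma~\ref{lem:norm}. Since $M_a\circ M_a$ is simple,
$\rr_{a,a}$ is a nonzero constant modulo $z-w$. Normalizing it to be $1$ gives (b)
and (c) for $a=b$. Next, $\epsilon\,\rr_{a^+,a}=0$ by Theorem~\ref{thm:strata},
because $\hM_{a^+}\circ\hM_a$ is a limit of objects $\Delta M$. So the linear form
$\rr_{a^+,a}\rr_{a,a^+}$ is a multiple of $z-w$. Finally, let $j,k$ be adjacent
vertices. Both $\rr_{k,j}\rr_{j,k}$ and $Q_{j,k}$ are combinations of
$z^{-\langle h_j,\al_k\rangle}$ and $w^{-\langle h_k,\al_j\rangle}$ with nonzero
coefficients. The Dynkin diagram is a tree, so we can rescale the variables of the
$\hM_j$ to make these polynomials proportional for every edge.

We obtain a rigid duality datum, and hence a functor $\mathscr S_i$. It commutes
with $\D$, so it induces $\mathbf T_i$. The modules $M_j^*$ for $j\ne i$ and their
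affinizations are obtained from the $M_j$ by the automorphism of $R$ which
reverses words. The same argument then gives a functor $\mathscr S_i^*$ inducing
$\mathbf T_i^{-1}$. By Lemma~\ref{lem:trivial}, $\mathscr S_i\mathscr S_i^*$ and
$\mathscr S_i^*\mathscr S_i$ are equivalences, and so is $\mathscr S_i$. Applying
that lemma to one side of a braid relation composed with the inverse of the other
side proves the last two assertions.
\end{proof}

\subsection{Quantum affine algebras}

Let $\g$ be simply laced, let $\kk$ be an algebraic closure of $\mathbb C(v)$, and
take $Q_{i,j}(z,w)=\pm(z-w)$ for adjacent vertices. Let $\mathscr C^0$ be the
Hernandez--Leclerc category of finite-dimensional modules over the untwisted
quantum affine algebra of $\g$ with parameter $v$. A Dynkin quiver $Q$ with a
height function gives a Schur--Weyl functor $F_Q\colon R\gmod\to\mathscr C^0$
(\cite{KKK,KKK2}). We use the following known facts.

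\begin{enumerate}[(1)]
\item The modules $V_{(i,n)}=\D^nF_Q(L(i))$ are fundamental. Let $\widehat V_a$ be
their affinizations, completed at the spectral parameter $1$. The
$\kk[[z,w]]$-linear morphisms
$\widehat V_a\otimes\widehat V_b\to\widehat V_b\otimes\widehat V_a$ are freely
generated by the renormalized R-matrices, which satisfy the Yang--Baxter equation.
Their composites are units times $z-w$ when $\hQ_{a,b}$ is not constant, and units
otherwise. For $a=b$, the normalized R-matrix is a generator, has square $1$, and
is the identity at $z=w$ (\cite{Kas,KKK,PBW}).
\item Let $S_1,\dots,S_N$ be the cuspidal $R$-modules for a reduced expression of
the longest element adapted to $Q$. The products
$S_N^{\circ m_N}\circ\dots\circ S_1^{\circ m_1}$ have simple heads, which exhaust
the simple modules, and their other composition factors are smaller for a suitable
order (\cite{Mc}).
\item Put $W_{k+nN}=\D^nF_Q(S_k)$. These are the fundamental modules of
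$\mathscr C^0$. Every simple module of $\mathscr C^0$ is the image of a morphism
from a standard module
$\cdots\otimes W_1^{\otimes m_1}\otimes W_0^{\otimes m_0}\otimes\cdots$ to the
reversed product (\cite{Kas,KKK2,PBW}).
\item Standard modules are local Weyl modules. That is, each is generated by a
highest weight vector, and maps onto every finite-dimensional module generated by
a highest weight vector with the same Drinfeld polynomials (\cite{CM,FL}).
\end{enumerate}

\begin{thm}\label{thm:HL}
The functor $F_Q$ extends to an equivalence of monoidal categories
$\hC^{\mathrm u}\simeq\mathscr C^0$. Consequently the $\mathscr S_i$ induce exact
monoidal autoequivalences of $\mathscr C^0$, which satisfy the braid relations in
the sense of Theorem~\ref{thm:braid}.
\end{thm}

\begin{proof}
By (1) and Lemma~\ref{lem:norm}, the datum defining $F_Q$ extends to a rigid
duality datum. So $F_Q$ extends to an exact monoidal functor
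$F\colon\hC^{\mathrm u}\to\mathscr C^0$. Put $S_{k+nN}=\D^nS_k$, and let
$\mathcal X$ consist of the nontrivial products
$\cdots\circ S_1^{\circ m_1}\circ S_0^{\circ m_0}\circ\cdots$. Their levels
decrease, so they have the form $\Delta M$. By (2) and its contragredient form,
these modules $M$ have simple heads and smaller remaining composition factors. By
induction on the order, $\mathcal X$ generates $\cT^{\le0}$ as in
Lemma~\ref{lem:ff}.

For $Z\in\mathcal X$, the module $W=FZ$ is a local Weyl module of highest weight
$\lambda\ne0$, so $\Hom(W,\one)=0$. Let $0\to\one\to E\to W\to0$ be an extension.
The weight space $E_\lambda$ is one-dimensional, and $E_{\lambda+\al_i}=0$ for all
$i$. By (4), the submodule generated by $E_\lambda$ is a quotient of $W$. It maps
onto $W$, so the extension splits. Also $\Ext^1(\one,\one)=0$, since the Chevalley
generators $e_i,f_i$ vanish on a module whose only weight is $0$.

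By Lemma~\ref{lem:ff}, $F$ is fully faithful and its image is closed under
extensions. By (3), the image contains all simple modules. Hence $F$ is an
equivalence. Finally, forgetting the grading of the data in
Theorem~\ref{thm:braid} gives endofunctors of $\hC^{\mathrm u}$. By
Theorem~\ref{thm:univ}, they satisfy the same relations as the graded ones.
\end{proof}

\end{document}
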